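\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Hk}{\mathscr H}
\newcommand{\sF}{\mathsf F}
\newcommand{\sU}{\mathsf U}
\newcommand{\sY}{\mathsf Y}
\newcommand{\tX}{\widetilde X}
\newcommand{\tY}{\widetilde Y}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fa}{\mathfrak a}
\newcommand{\be}{\mathbf e}
\newcommand{\bv}{\mathbf v}
\newcommand{\bm}{\mathbf m}
\newcommand{\bn}{\mathbf n}
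\newcommand{\hw}{\widehat\omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}

\title[The Friedberg--Jacquet comparison for unitary groups]{The Friedberg--Jacquet comparison for unitary and general linear groups over all local and global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare the Shalika--Whittaker relative trace formula of the unitary group $\mathrm U(n,n)$, attached to any quadratic \'etale algebra, with the Kuznetsov formula of $\SO_{2n+1}$. For the split algebra this is the Friedberg--Jacquet comparison for $\GL_{2n}$, whose fundamental lemma was proved by Mao and Wan for regular orbits over $p$-adic fields with $p$ odd. For split and nonsplit algebras alike, we prove the fundamental lemma for the whole Hecke algebra and all relevant orbits in every characteristic, smooth transfer over every local field including $\mathbb R$ and $\mathbb C$, and the identity of the two trace formulas over every global field.
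\end{abstract}

\maketitle

\section{Introduction}

Mao and Wan \cite{MW} recently proved the fundamental lemma for the Friedberg--Jacquet relative trace formula in all ranks. We extend their theorem in three directions. First, we replace $\GL_{2n}$ by the quasi-split unitary group of an arbitrary quadratic \'etale algebra, so that their theorem becomes the case of a split place. Second, we remove the restrictions on the field and on the orbits. Third, we prove smooth transfer at all places and deduce the global identity. All three rest on an involution which makes the two sides look alike after a fiberwise Fourier transform.

\subsection{The two relative trace formulas}

Let $F$ be a local field, $\psi$ a nontrivial additive character, and $E/F$ a quadratic \'etale algebra with quadratic character $\eta$. Let $G=\mathrm U(n,n)$; if $E=F\times F$, then $G=\GL_{2n}$. A nondegenerate Hermitian matrix $A$ of size $n$ defines a \emph{Shalika subgroup} $S_A$. It is the semidirect product of $\mathrm U(A)$ with the group of matrices $\left(\begin{smallmatrix}1&0\\W&1\end{smallmatrix}\right)$, $W$ Hermitian, and it carries the character $\psi(-\tr AW)$. The test functions on the first side form the space
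\[
\cS(X)=\bigoplus_A\cS(S_A\backslash G,\psi),
\]
where $A$ runs over the isometry classes. For split $E$ there is one class, and this is the usual Shalika space. On the second side we take the test functions of the Kuznetsov formula of the split group $G'=\SO_{2n+1}$, presented in \S\ref{ss:spaces} as a space $\cS(X')$.

On both sides the regular orbits of the Whittaker group are indexed by $c\in T=(F^\times)^n$. We write $O(\phi,c)$ for the orbital integrals, defined in \eqref{eq:orb}. We say that $\phi\in\cS(X)$ \emph{matches} $\phi'\in\cS(X')$ if
\begin{equation}\label{eq:match}
\gamma(c)\,O(\phi,c)=O(\phi',c)\quad(c\in T),\qquad \gamma(c)=\eta(c_2c_3^2\cdots c_n^{n-1}).
\end{equation}

\subsection{History}

For split $E$ and $n=2$, the comparison and its unit fundamental lemma are due to Friedberg and Jacquet \cite{FJ2}, and the Hecke algebra was treated by Mao and Rallis \cite{MR}. In general rank it is a case of a conjecture of Mao, Wan and Zhang \cite{MWZ}. The closest earlier result is \cite[Theorem~A]{MW}: the Hecke fundamental lemma for split $E$, regular orbits, and $F$ of characteristic $0$ and odd residual characteristic.

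For nonsplit $E$ and $n=2$, unramified Shalika functions have been studied through the theta correspondence \cite{CG}. We know of no earlier comparison for nonsplit $E$ in general rank. On the locus $|\det c|=1$, its unit fundamental lemma is the Jacquet--Ye fundamental lemma, proved by Ng\^o \cite{Ngo} and Jacquet \cite{J3}; see also \cite{MW2} for spherical functions on Hermitian matrices. Smooth transfer in the Jacquet--Ye setting is due to Jacquet \cite{J1,J2} and, over $\mathbb R$, to Aizenbud and Gourevitch \cite{AG2}.

\subsection{Main results}

Call the data \emph{unramified} if $F$ is nonarchimedean, $E/F$ is split or unramified, and the conductor of $\psi$ is the ring of integers $\cO$. In that case let $K=G(\cO)$, let $\Hk,\Hk'$ be the spherical Hecke algebras of $G,G'$, acting by right translation $\rho$, and let $\phi^\circ,\phi'^\circ$ be the basic functions. Write $x_i$ and $z_i$ for the Satake parameters of $G$ and $G'$. The standard embedding of $\mathrm{Sp}_{2n}(\mathbb C)$ gives a homomorphism $b:\Hk\to\Hk'$:
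\[
(x_1,\dots,x_{2n})=(z_1,\dots,z_n,z_n^{-1},\dots,z_1^{-1})\ \text{ if $E$ is split},\qquad x_i=z_i^2\ \text{ if $E$ is a field}.
\]

\begin{thmA}
Let the data be unramified, with no condition on the characteristic of $F$ or of its residue field. Then $\rho(h)\phi^\circ$ matches $\rho(b(h))\phi'^\circ$ for every $h\in\Hk$.

More precisely, every $\phi\in\cS(X)^K$ matches $\rho(\iota(\phi))\phi'^\circ$ for a unique $\iota(\phi)\in\Hk'$. The map $\iota:\cS(X)^K\to\Hk'$ is bijective, $\iota(\phi^\circ)=1$, and $\iota(\rho(h)\phi)=b(h)\iota(\phi)$.
\end{thmA}

For split $E$, the conventions of \cite{MW} are obtained by permuting the basis, conjugating by diagonal matrices of signs, and putting $c_i=(-1)^{i+1}a_i^{-1}$.

On both sides the relevant orbits, singular ones included, are indexed by the data
\[
o=(m;n_1,\dots,n_s;c_1,\dots,c_s),\qquad m\ge0,\quad n_i\ge1,\quad m+\textstyle\sum n_i=n,\quad c_i\in F^\times .
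\]
Let $\lambda$ be the Weil index of the function $\psi(x\bar x)$ on $E$.

\begin{thmB}
Let $F$ be any local field and $E/F$ any quadratic \'etale algebra.
\begin{enumerate}
\item Every $\phi\in\cS(X)$ matches some $\phi'\in\cS(X')$, and conversely.
\item If $\phi$ matches $\phi'$, then $\gamma(o)O(\phi,o)=O(\phi',o)$ for every $o$. Here $\gamma(o)=\lambda^{e_0}\eta(c_1^{e_1}\cdots c_s^{e_s})$, with integers $e_i$ depending only on $(m;n_1,\dots,n_s)$.
\end{enumerate}
\end{thmB}

In particular Theorem~A holds on all relevant orbits. For split $E$ every $\gamma(o)$ is $1$.

\begin{thmC}
Let $E/k$ be a quadratic \'etale algebra over a global field. Let $\phi=\otimes\phi_v$ and $\phi'=\otimes\phi'_v$ be basic at almost all places, and suppose they match at every place. Then the relative trace distributions \eqref{eq:global} satisfy $I(\phi)=I(\phi')$. Every factorizable test function on either side belongs to such a pair.
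\end{thmC}

In \S\ref{ss:twist} we allow a character $\chi\circ\det$ on the Shalika subgroup of $\GL_{2n}$, with $\mathrm{GSpin}_{2n+1}$ in place of $\SO_{2n+1}$. We do not study the spectral expansions.

\subsection{The strategy}

\emph{(a) An involution.} On each side we enlarge $X\times F^\times$ to a vector bundle $\tX$. A fiberwise Fourier transform carries its Schwartz space to that of an affine bundle $\tY$, and $\tY$ has a natural involution. On regular orbits the two involutions are given by the same formula. The idea of comparing the two sides through compatible Hankel transforms is taken from \cite{MW}, which builds on Jacquet's work. Our involutions are geometric forms of the functional equations of the zeta integrals of Friedberg--Jacquet \cite{FJ1} and Novodvorsky \cite{Nov}. They preserve Schwartz functions, and they do not need the Godement--Jacquet transform, which is not available on $\mathrm U(n,n)$.

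\smallskip\noindent\emph{(b) The unit element.} The basic functions of $\tY$ are fixed by the involution. We show that this symmetry and two support conditions determine their orbital integrals. The argument is a variant of Jacquet's support argument in \cite{J3}.

\smallskip\noindent\emph{(c) The Hecke algebra.} The involution produces enough operators to generate all spherical functions from the basic one. The homomorphism $b$ is then read off from the boundary of $\tX$.

\smallskip\noindent\emph{(d) Singular orbits and transfer.} Following the inductive scheme of \cite{J1,J2,AG2}, we reduce to smaller rank away from a single orbit. The involution moves that orbit into the region where induction applies.

\subsection{Structure of the paper}

Section~\ref{sec:not} describes the spaces and their orbits. Section~\ref{sec:four} carries out (a), Section~\ref{sec:FL} carries out (b) and (c), and Section~\ref{sec:tr} carries out (d). Section~\ref{sec:gl} proves Theorem~C. Appendix~\ref{app:H} treats Hermitian matrices, and Appendix~\ref{app:geom} classifies the relevant orbits.

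\section{Notation and basic facts}\label{sec:not}

\subsection{Measures and Schwartz spaces}

The measures on $F$ and $E$ are self-dual for $\psi$ and $\psi\circ\Tr_{E/F}$. Matrix spaces and unipotent groups carry the product measures in their coordinates. We have $\lambda^2=\eta(-1)$, and $\lambda=1$ if $E$ is split or the data are unramified.

For a smooth variety $M$, $\cS(M)$ is the Schwartz space of $M(F)$, in the sense of \cite{AG1} if $F$ is archimedean. Schwartz functions extend by zero from open subvarieties and restrict surjectively to closed ones, and $\cS(M_1\cup M_2)=\cS(M_1)+\cS(M_2)$ for open $M_i$. We also use \emph{twisted} Schwartz functions, obtained by integrating a Schwartz function on a $\mathbb G_a$-torsor over $M$ against $\psi$.

Let a unipotent group $N$ act on the right on $M$ and on the torsor. Let $\vartheta:N\to\mathbb G_a$ be a homomorphism and put $\theta=\psi\circ\vartheta$. For $u$ in the stabilizer $N_\xi$ of a point $\xi$ we have $f(\xi u)\theta(u)=\psi(\vartheta_\xi(u))f(\xi)$, where $\vartheta_\xi:N_\xi\to F$ combines $\vartheta$ with the action on the fiber of the torsor. We call $\xi$ \emph{relevant} if $\vartheta_\xi=0$ and \emph{irrelevant} if $\vartheta_\xi$ is onto. Two functions are \emph{equivalent} if every distribution with the equivariance of $f\mapsto\int f(\xi u)\theta(u)\,du$ takes the same value on them.

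\begin{lemma}[{\cite[6.9, 6.15]{BZ}, \cite[\S2.2.3]{AG2}}]\label{lem:remove}
Let $Z\subset M$ be a closed $N$-stable subvariety all of whose $F$-points are irrelevant. Then every element of $\cS(M)$ is equivalent to an element of $\cS(M\smallsetminus Z)$.
\end{lemma}

For twisted functions, apply the references to the action of $N\times\mathbb G_a$ on the torsor.

\subsection{Kloosterman integrals on Hermitian matrices}

Let $H_n$ be the space of Hermitian matrices over $E$, and put $\widehat\varphi(A)=\int\varphi(W)\psi(\tr AW)\,dW$. The upper unitriangular group $N_n(E)$, with $\vartheta(u)=\sum\Tr u_{i,i+1}$, has two actions on $H_n$:
\[
W\mapsto u^*Wu\qquad\text{and}\qquad A\mapsto u^{-1}Au^{*-1}.
\]
They are exchanged, compatibly with $\vartheta$, by an antidiagonal matrix with alternating signs. For split $E$ they are the actions $W\mapsto v^tWu$ and $A\mapsto u^{-1}Av^{-t}$ of $N_n(F)^2$ on $\Mat_n(F)$. For diagonal $a,c\in T$ put
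\begin{align*}
\Omega^+\varphi(a)&=(\eta|\cdot|)(a_1^{n-1}a_2^{n-2}\cdots a_{n-1})\int\varphi(u^*au)\theta(u)\,du,\\
\Omega^-\varphi(c)&=(\eta|\cdot|)(c_2c_3^2\cdots c_n^{n-1})\int\varphi(u^{-1}cu^{*-1})\theta(u)\,du .
\end{align*}
Functions on $H_n$ and on $\Mat_n(F)$ \emph{match} for the first or second action if they have the same $\Omega^+$ or $\Omega^-$, respectively. A \emph{Kloosterman pair} $(\omega,\hw)$ of rank $n$ is a finite sum of pairs $(\Omega^+\varphi,\ \lambda^{-n(n-1)/2}\Omega^-\widehat\varphi)$ with $\varphi\in\cS(H_n)$, where $E$ may vary from term to term. In rank one it is a Schwartz function on $F$ together with its Fourier transform.

The next two propositions are due to Jacquet \cite{J1,J2} and Aizenbud--Gourevitch \cite{AG2}. We need them in every characteristic, so we give proofs in Appendix~\ref{app:H}.

\begin{proposition}\label{prop:inv}
Let $(\omega,\hw)$ be a Kloosterman pair of rank $n>1$. For each $a\in F^\times$ there is a Kloosterman pair $(\omega_a,\hw_a)$ of rank $n-1$ with $\omega_a=\omega(a,\cdot)$ and the following property. For $c'=(c_2,\dots,c_n)$, the function $\hw(\cdot,c')$ extends to an element of $\cS(F)$, and
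\begin{equation}\label{eq:inv}
\int_F\hw(c_1,c')\psi(-ac_1)\,dc_1=\psi\Bigl(-\frac1{ac_2}\Bigr)\hw_a(c').
\end{equation}
Consequently, by induction, $\omega=0$ if and only if $\hw=0$.
\end{proposition}

\begin{proposition}\label{prop:JY}
Fix either action, and let $w_j$ be the antidiagonal matrix of ones of size $j$.
\begin{enumerate}
\item Every element of $\cS(H_n)$ matches an element of $\cS(\Mat_n)$, and conversely.
\item The matrices $\diag(c_1w_{n_1},\dots,c_sw_{n_s})$, $c_i\in F^\times$, represent the relevant nondegenerate orbits. All other nondegenerate orbits are irrelevant.
\item Matching functions have the same integral over each of these orbits, up to a factor $\lambda^{e_0}\eta(\prod c_i^{e_i})$ whose exponents depend only on the $n_i$.
\end{enumerate}
\end{proposition}

\subsection{The two sides}\label{ss:spaces}

Groups act on row vectors. On each side we define \emph{Lagrangians} $L$, a vector space $\cA(L)$, an affine space $\cY(L)$ under the dual of $\cA(L)$, and an $F^\times$-torsor of \emph{scales} on $L$. A basis of $L$ determines a scale, and a scale $\nu$ determines a determinant $\det_\nu:\cA(L)\to F$, with $\det_{\tau\nu}=\tau\det_\nu$. We put $L_0=\langle e_1,\dots,e_n\rangle$ and write $\nu_0$ for the scale of this basis.

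\smallskip\noindent\emph{The unitary side.} Let $V=\{(p,r):p,r\in E^n\}$, with basis $e_1,\dots,e_n,e_{-1},\dots,e_{-n}$ and skew-Hermitian form $p_1r_2^*-r_1p_2^*$, and let $G=\mathrm U(V)$. For $g\in\GL_n(E)$ and $Z\in H_n$ put
\[
(p,r)\bm(g)=(pg,rg^{*-1}),\qquad (p,r)\bn(Z)=(p,r+pZ).
\]
Let $N=\{\bm(u)\bn(Z):u\in N_n(E),\ Z\in H_n\}$, with $\vartheta(\bm(u)\bn(Z))=\vartheta(u)+Z_{nn}$.

A Lagrangian is a free isotropic submodule of rank $n$. Let $\cA(L)$ be the space of Hermitian forms on $L$, and $\cY(L)$ the set of Lagrangian complements of $L$. A scale is a nonzero linear functional on the $F$-line of Hermitian forms on $\wedge^nL$. Thus $\cA(L_0)=H_n$, and $\cY(L_0)$ consists of the $y_W=\{(rW,r)\}$ with $W\in H_n$. The pairing is $\langle A,W\rangle=\tr AW$. If $L$ is spanned by basis vectors, let $y_L$ be the span of the others.

\smallskip\noindent\emph{The orthogonal side.} To include characteristic $2$, we work in dimension $2n+2$. Let $V=\{(p,z_+,z_-,r)\}=F^n\oplus F^2\oplus F^n$, with basis $e_i,e_+,e_-,e_{-i}$, quadratic form $Q=pr^t+z_+z_-$, and polar form $(\,,)$. The group $G'=\SO_{2n+1}$ is the stabilizer of $\be=e_++e_-$ in the connected group $\SO(V)$. It contains the elements
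\begin{align*}
(p,z_+,z_-,r)\bm(g)&=(pg,z_+,z_-,rg^{-t}),\\
(p,z_+,z_-,r)\bn(x,Z)&=(p,\ z_++px,\ z_--px,\ r+(z_+-z_-)x^t+pZ),
\end{align*}
where $x$ is a column and $pZp^t=(px)^2$ for all $p$.

A Lagrangian is an $n$-dimensional subspace $L\subset\be^\perp$ on which $Q=0$. It lies in a unique maximal singular subspace $L^+$ of $V$ in the family of $L_0+Fe_+$, and $L=L^+\cap\be^\perp$. Put $\cA(L)=\mathrm{Hom}(L,F^n)$ and
\[
\cY(L)=\{(b_1,\dots,b_n)\in(L^+)^n:\ (b_i,\be)=\delta_{in}\}.
\]
A scale is a nonzero element of $\wedge^nL$. Thus $\cA(L_0)$ consists of the maps $p\mapsto pA$, and $\cY(L_0)$ of the tuples $y_W$ with $b_i=(W_i,\delta_{in},0,0)$, where $W_i$ is the $i$-th row of $W\in\Mat_n(F)$. The pairing is again $\tr AW$. If $L$ is spanned by basis vectors, let $y_L=(0,\dots,0,e_\pm)$, with the sign for which $e_\pm\in L^+$.

A second copy of $N_n(F)$ acts by $b_j\mapsto\sum_iv_{ij}b_i$ and $A\mapsto Av^{-t}$, commuting with $G'$. We call it the \emph{auxiliary group}. On this side $N$ is the product of $\{\bm(u)\bn(x,Z):u\in N_n(F)\}$ with the auxiliary group, and $\vartheta=\sum(u_{i,i+1}+v_{i,i+1})+x_n$. In formulas common to both sides, one reads $E=F\times F$ and $\eta=1$ on the orthogonal side. When both sides occur together, orthogonal objects carry a prime.

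\smallskip\noindent\emph{The spaces.} On each side put
\[
X=\{(L,A):A\text{ nondegenerate}\},\qquad \tX=\{(L,\nu,A)\},\qquad \tY=\{(L,\nu,y)\},
\]
with $A\in\cA(L)$ and $y\in\cY(L)$. The invariant function $d=\det_\nu A$ identifies the open set $\{d\neq0\}$ of $\tX$ with $X\times F^\times$. Functions on $X$ and $\tX$ are always twisted: they depend also on $y\in\cY(L)$, subject to
\[
f(\ldots,A;y+w)=\psi(-\langle A,w\rangle)f(\ldots,A;y).
\]
For $\phi\in\cS(X)$ and $c\in T$ define
\begin{equation}\label{eq:orb}
O(\phi,c)=\int_N\phi\bigl((L_0,c;y_0)u\bigr)\theta(u)\,du .
\end{equation}
We say that $f\in\cS(\tX)$ matches $f'\in\cS(\tX')$ if their restrictions to every nonzero level of $d$ match in the sense of \eqref{eq:match}.

On the unitary side the stabilizer of $(L_0,A)$ is $S_A$, so $\cS(X)$ is the space of the introduction. On the orthogonal side $X'$ is the quotient of $G'$ by the unipotent radical of the stabilizer of $L_0$. Integrating $\phi'$ against $\theta$ over the auxiliary group gives its \emph{Whittaker function}. This maps $\cS(X')$ onto the Schwartz space of $G'$ modulo a generic character of the lower maximal unipotent subgroup, and \eqref{eq:orb} is the usual Kuznetsov orbital integral at $\bm(c)^{-1}$.

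\subsection{Descent}\label{ss:descent}

Let $0\le j<n$ and $i=n-j$. Let $X_j$ be the analogue of $X$ obtained by omitting $e_{\pm1},\dots,e_{\pm i}$; for $j=0$ it is a point. Let $\tX^j\subset\tX$ be the open set where the coordinates $p_1,\dots,p_i$ are independent on $L$ and $A$ is nondegenerate on their common kernel $L_1$. On the orthogonal side the second condition means that the last $j$ components of $A$ map $L_1$ onto $F^j$. The scale $\nu$ induces a scale on $L_1$. Let $D_j$ be the resulting determinant of $A|_{L_1}$. Extended by zero, it is an $N$-invariant regular function on $\tX$, since it is obtained by contracting $\nu$ with $p_1,\dots,p_i$ and pairing with $\wedge^jA$.

Let $U_j\subset N$ be the unipotent radical of the stabilizer of $\langle e_{-1},\dots,e_{-i}\rangle$. On the orthogonal side we include in $U_j$ the auxiliary block unipotent group of type $(i,j)$. At a point of $\tX^j$, the subspace $L_1$ has a canonical complement in $L$: its $A$-orthogonal, respectively the kernel of the last $j$ components of $A$. A unique element of the unipotent radical moves this complement to $\langle e_1,\dots,e_i\rangle$. On the orthogonal side, a unique auxiliary block unipotent element then makes $A$ block diagonal. Hence
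\[
\tX^j\simeq(H_i\times X_j\times F^\times)\times U_j,
\]
where the coordinate in $F^\times$ is $D_j$. For $f\in\cS(\tX)$, let $f^j$ be the function on $H_i\times X_j\times F^\times$ obtained by integrating over $U_j$ against $\theta$. It is Schwartz on each level of $D_j$, because the levels are closed in $\tX$. The map $f\mapsto f^j$ sends $\cS(\tX^j)$ onto $\cS(H_i\times X_j\times F^\times)$.

The regular orbital integrals of $f$ are those of $f^j$, and
\[
\gamma(c)=\gamma(c_1,\dots,c_i)\,\gamma(c_{i+1},\dots,c_n)\,\eta(c_{i+1}\cdots c_n)^i.
\]
Let $\eta_j$ be the locally constant function on $X_j$ given by $\eta$ of the discriminant of the form. We conclude that
\begin{equation}\label{eq:descent}
f\text{ matches }f'\iff\eta_j^i\,f^j\text{ matches }f'^j\text{ on every level of }D_j .
\end{equation}

\subsection{Relevant orbits}\label{ss:orbits}

Each side has a \emph{deepest orbit} $\fo_n\subset X$. For $n=0$ it is the point $X_0$.

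On the unitary side, order the basis as $(\bv_1,\dots,\bv_{2n})=(e_{-1},\dots,e_{-n},e_n,\dots,e_1)$, so that $N$ adds earlier vectors to later ones. For $L$ spanned by basis vectors, $N=N_L^0N_L^+N_L^-$. Here $N^0_L$ preserves $L$ and $y_L$, $N^+_L$ fixes $L$ pointwise, and $N^-_L$ fixes $y_L$ pointwise. The group $N^+_L$ acts on $\cY(L)$ by translations. Put
\[
\fa_L=\{A\in\cA(L):\langle A,u\rangle=\vartheta(u)\text{ for all }u\in N_L^+\}.
\]
Let $L_*=\langle\bv_1,\bv_3,\dots,\bv_{2n-1}\rangle$. Then $\fa_{L_*}$ consists of the Hermitian matrices which vanish above the antidiagonal and have prescribed entries $\pm1$ on it. By Gaussian elimination it is one orbit of $N^0_{L_*}$, and $\vartheta$ vanishes on that group. Thus $\fo_n=(\{L_*\}\times\fa_{L_*})N^-_{L_*}$ is a relevant orbit. We put
\[
O(\phi,\fo_n)=\int_{N^-_{L_*}}\int_{\fa_{L_*}}\phi\bigl((L_*,A;y_{L_*})u\bigr)\theta(u)\,dA\,du .
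\]

On the orthogonal side let $L_*=\langle e_{-1},\dots,e_{-n}\rangle$, and let $A_*=\diag((-1)^i)$ in this basis. Let $\fo_n$ be the orbit of $(L_*,A_*)$. The stabilizer is given by $v=A_*uA_*$, and $\bn(x,Z)$ moves the last vector of $y_{L_*}$ by $(-1)^nx^t$. Hence the orbit is relevant. The auxiliary group acts simply transitively on it, and $O(\phi,\fo_n)$ is the integral against $\theta$ over that group.

\begin{proposition}\label{prop:orbits}
On either side, a point of $\tX$ which is not irrelevant either lies in $\fo_n\times F^\times$, or lies in some $\tX^m$ with $m<n$ and has its $X_m$-component in $\fo_m$.
\end{proposition}

The proof is in Appendix~\ref{app:geom}. In the second case $m$ is the least index with $D_m\ne0$. By Proposition~\ref{prop:JY}(2), the relevant orbits in $X$ are therefore those of $\{\diag(c_1w_{n_1},\dots,c_sw_{n_s})\}\times\fo_m$, and all others are irrelevant. We define $O(\phi,o)$ by integrating over $U_m$ (if $m<n$), then over $\fo_m$, then over the orbit in $H_{n-m}$. These integrals converge, since orbits of a unipotent group on the quasi-affine variety $X$ are closed.

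\section{Fourier compatibility}\label{sec:four}

\subsection{The Fourier transform and the involution}

A scale $\nu$ determines a measure $d_\nu w$ on the dual of $\cA(L)$, invariantly under the group, with $d_{\tau\nu_0}w=|\tau|^{-n}dW$. The fiberwise Fourier transform
\[
(\sF\Phi)(L,\nu,A;y)=\int\Phi(L,\nu,y+w)\,\psi(\langle A,w\rangle)\,d_\nu w
\]
is an equivariant isomorphism $\cS(\tY)\to\cS(\tX)$. We now define an open set $\tY^\flat\subset\tY$ and an involution $\sigma(L,\nu,y)=(L^\sigma,\nu^\sigma,y^\sigma)$ of it.

\smallskip\noindent\emph{The unitary side.} Put $\tY^\flat=\tY$, $L^\sigma=y$ and $y^\sigma=L$. The scales of bases of $L$ and $L^\sigma$ pair to the norm of the Gram determinant of the two bases. Let $\nu^\sigma$ be the scale which pairs to $1$ with $\nu$.

\smallskip\noindent\emph{The orthogonal side.} Let $\tY^\flat$ be the set where $b_1,\dots,b_{n-1}$ are independent. There the $b_i$ span a singular subspace of dimension $n$, which determines $L^+$ and $L$. Put
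\[
y^\sigma=(-b_1,\dots,-b_{n-1},\be-b_n).
\]
This is the image of $y$ under the negative of the reflection in $\be$. It is a tuple of the same kind, and it determines $L^\sigma$. The plane $\Pi=\langle b_n,\be-b_n\rangle$ is hyperbolic. Both $L$ and $L^\sigma$ are maximal singular subspaces of $\Pi^\perp$ containing $B=\langle b_1,\dots,b_{n-1}\rangle$. They are distinct, since $L+Fb_n$ and $L+F(\be-b_n)$ lie in opposite families. So the lines $L/B$ and $L^\sigma/B$ are in duality. If $\nu=b_1\wedge\dots\wedge b_{n-1}\wedge l$, put $\nu^\sigma=b_1\wedge\dots\wedge b_{n-1}\wedge l^\sigma$, where $(l,l^\sigma)=1$.

Points outside $\tY^\flat$ are irrelevant. Indeed, if $b_k+\sum_{i<k}\alpha_ib_i=0$ with $k<n$, then adding $s$ times this combination to $b_{k+1}$ fixes the point and has $\vartheta=s$. By Lemma~\ref{lem:remove}, every element of $\cS(\tX')$ is equivalent to an element of $\sF\cS(\tY'^\flat)$.

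\smallskip
On both sides $\sigma$ commutes with $N$ and with $G$, respectively $G'$. For $\Phi\in\cS(\tY^\flat)$ we define the \emph{Hankel transform}
\[
\sU(\sF\Phi)=\sF(\Phi\circ\sigma).
\]

\begin{lemma}\label{lem:swap}
On both sides, for $a\in T$ there is $u_a\in N$ with $\vartheta(u_a)=1/a_n$ and
\[
\sigma(L_0,\tau\nu_0,y_a)=\bigl(L_0,\ \tau^{-1}(\det a)^2\nu_0,\ y_{-a}\bigr)\,u_a .
\]
\end{lemma}

\begin{proof}
On the unitary side take $u_a=\bn(a^{-1})$. Then $L_0u_a=y_a$ and $y_{-a}u_a=L_0$. The Gram matrix of the bases $(e_i)$ and $(e_iu_a)$ is $a^{-1}$, which gives the scale.

On the orthogonal side take $u_a=\bn(x,xx^t)$ with $x=(0,\dots,0,1/a_n)^t$. It fixes $e_i$ for $i<n$, and it sends $-a_ne_n+e_+$ to $-a_ne_n+e_-$. Hence $y_{-a}u_a=y_a^\sigma$. The scale follows from $b_i=a_ie_i$ for $i<n$ and $(e_n,e_nu_a)=a_n^{-2}$.
\end{proof}

\subsection{The action on orbital integrals}

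For $\Phi\in\cS(\tY)$ and $\tau\in F^\times$ put
\[
\Phi_\tau(W)=\int_{U_0}\Phi\bigl((L_0,\tau\nu_0,y_W)u\bigr)\theta(u)\,du,\qquad\Theta\Phi(\tau,a)=\Omega^+\Phi_\tau(a).
\]
As in \S\ref{ss:descent}, $\Phi_\tau\in\cS(H_n)$. By the definition of $\sF$,
\begin{equation}\label{eq:FPhi}
(\sF\Phi)^0(\cdot,\tau)=|\tau|^{-n}\,\widehat{\Phi_\tau}.
\end{equation}
Put $\epsilon=\eta(-1)^{n(n-1)/2}$. For $\Phi\in\cS(\tY^\flat)$, Lemma~\ref{lem:swap} gives
\begin{equation}\label{eq:swap}
\Theta(\Phi\circ\sigma)(\tau,a)=\epsilon\,\psi(-1/a_n)\,\Theta\Phi\bigl(\tau^{-1}(\det a)^2,-a\bigr).
\end{equation}

\begin{theorem}[Fourier compatibility]\label{thm:compat}
If $f\in\cS(\tX)$ matches $f'\in\sF\cS(\tY'^\flat)$, then $\epsilon\,\sU f$ matches $\sU f'$.
\end{theorem}

\begin{proof}
By \eqref{eq:FPhi} and Proposition~\ref{prop:inv}, $\sF\Phi$ matches $\sF\Phi'$ if and only if $\lambda^{n(n-1)/2}\Theta\Phi=\Theta\Phi'$. Now apply \eqref{eq:swap} on both sides.
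\end{proof}

\section{The fundamental lemmas}\label{sec:FL}

In this section the data are unramified, so $\lambda=\epsilon=1$. Let $\varpi$ be a uniformizer, $q$ the order of the residue field, and $\Lambda\subset V$ the standard lattice. For $a\in T$ we write $\val a\in\mathbb Z^n$ for its vector of valuations.

\subsection{An uncertainty principle}

\begin{lemma}\label{lem:unc}
Let $(\omega,\hw)$ be a nonzero Kloosterman pair and $\alpha\in\mathbb Z$. Suppose that $\omega$ is supported on $\val\det a\ge\alpha$ and $\hw$ on $\val\det c\ge-\alpha$. Then there is $\mu\in\mathbb Z^n$ with $\mu_1\le\dots\le\mu_n$ and $\sum\mu_i=\alpha$ such that $\omega$ is a nonzero constant on $\{\val a=\mu\}$.
\end{lemma}

\begin{proof}
The function $\omega$ is locally constant. The products $a_1\cdots a_i$ are minors of $u^*au$, so they are bounded on its support. Hence $\val a$ has a lexicographically least value on the support. It suffices to prove the following two statements by induction on $n$, allowing the zero pair in (b).
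\begin{enumerate}
\item[(a)] The entries of this least value have sum $\alpha$.
\item[(b)] Suppose that $\sum\mu_i=\alpha$ and that $\val a\ge\mu$ lexicographically on the support. Then $\omega$ is a constant $\kappa$ on $\{\val a=\mu\}$, and $\hw=q^{-\alpha}\kappa$ on
\[
C(\mu)=\{c:\ \val c_1\ge-\mu_1,\ \ \val c_i=-\mu_i\text{ for }i>1\}.
\]
Moreover $\kappa=0$ unless $\mu_1\le\dots\le\mu_n$.
\end{enumerate}
For $n=1$, $\omega$ is supported on $\varpi^\alpha\cO$ and invariant under it, and both statements follow.

Let $n>1$, and let $\mu_1$ be any lower bound for $\val a_1$ on the support. Write $g_{c'}(a)$ for the function \eqref{eq:inv}. By its right side, $g_{c'}$ is supported in $\varpi^{\mu_1}\cO$. By its left side, it is invariant under translation by $\varpi^\alpha(\det c')\cO$. Hence $g_{c'}=0$ unless $\val\det c'\ge\mu_1-\alpha$. So for $\val a=\mu_1$, the pair $(\omega_a,\hw_a)$ satisfies the support conditions with $\alpha-\mu_1$ in place of $\alpha$. Taking for $a$ the first coordinate of a lexicographically least point proves (a).

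For (b) put $\mu'=(\mu_2,\dots,\mu_n)$. By induction, for $\val a=\mu_1$ the function $\omega_a$ is a constant $\kappa(a)$ on $\{\val=\mu'\}$, and
\[
g_{c'}(a)=q^{\mu_1-\alpha}\kappa(a)\,\psi\bigl(-1/(ac_2)\bigr)\qquad(c'\in C(\mu')).
\]
For these $c'$, the function $g_{c'}$ is invariant under $a\mapsto a'=a+\varpi^{\mu_1+\mu_2}c_2z$, $z\in\cO$. Suppose $\kappa(a)\ne0$. For $c_2$ small we have $\kappa(a')=\kappa(a)$, and hence $\psi(\varpi^{\mu_1+\mu_2}z/(aa'))=1$. Letting $c_2\to0$ gives $\mu_1\le\mu_2$.

Now take $\val c_2=-\mu_2$. Then $g_{c'}$ is constant on $\varpi^{\mu_1}\cO$. Either $\kappa(\cdot)$ vanishes identically, or $\mu_1\le\mu_2$ and the factor $\psi(-1/(ac_2))$ is $1$. In both cases $\kappa(\cdot)$ is a constant $\kappa$, and $g_{c'}=q^{\mu_1-\alpha}\kappa\mathbf 1_{\varpi^{\mu_1}\cO}$. Fourier inversion gives the value of $\hw$ on $C(\mu)$, which proves (b).
\end{proof}

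\subsection{The unit element}

A scale is a \emph{unit} if it is an $\cO^\times$-multiple of the scale of a basis of $L\cap\Lambda$. A point $y\in\cY(L)$ is \emph{integral} if $\Lambda=(L\cap\Lambda)\oplus(y\cap\Lambda)$, respectively if all $b_i\in\Lambda$. Let $\Phi^1$ be the characteristic function of the points of $\tY$ with $\nu$ a unit and $y$ integral. For integral $y$,
\[
\sF\Phi^1(L,\nu,A;y)=\begin{cases}1&\text{if $\nu$ is a unit and $A$ is integral on $L\cap\Lambda$},\\0&\text{otherwise.}\end{cases}
\]
The restriction of $\sF\Phi^1$ to $d=1$ is the basic function $\phi^\circ$.

On the unitary side put $\Phi^\circ=\Phi^1$. On the orthogonal side, define $\Phi^\circ$ by requiring in addition that $b_1,\dots,b_{n-1}$ be independent modulo $\varpi$. The construction of $\sigma$ works over $\cO$, so $\Phi^\circ\circ\sigma=\Phi^\circ$. Put $f^\circ=\sF\Phi^\circ$; then $\sU f^\circ=f^\circ$.

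On the orthogonal side, $\Phi^1-\Phi^\circ$ has integral zero against $\theta$ over every auxiliary orbit in $\tY^\flat$. To see this, partition its support according to the least $k<n$ for which some $b_k+\sum_{i<k}\alpha_ib_i$, with $\alpha_i\in\cO$, lies in $\varpi\Lambda$. Adding $s$ times this vector to $b_{k+1}$, with $s\in\varpi^{-1}\cO$, preserves the $k$-th part and multiplies $\theta$ by $\psi(s)$. So the integral over $b_{k+1}$ vanishes. It follows that $\Theta\Phi^\circ=\Theta\Phi^1$. By \eqref{eq:FPhi} and Proposition~\ref{prop:inv}, $f^\circ$ and $\sF\Phi^1$ have the same regular orbital integrals.

\begin{theorem}\label{thm:unit}
The function $f^\circ$ matches $f'^\circ$. In particular $\phi^\circ$ matches $\phi'^\circ$.
\end{theorem}

\begin{proof}
We must show that $\Delta=\Theta\Phi^\circ-\Theta\Phi'^\circ$ is zero. It depends on $\tau$ only through $\val\tau$, and by \eqref{eq:swap}
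\begin{equation}\label{eq:sym}
\Delta(\tau,a)=\psi(-1/a_n)\,\Delta\bigl(\tau^{-1}(\det a)^2,-a\bigr).
\end{equation}
If $u\in U_0$ and $\tau\nu_0u$ is a unit scale, then $|\tau|\le1$, with equality exactly when $u$ is integral. So $\Phi^1_\tau=0$ for $\val\tau<0$. For $\val\tau=0$, $\Phi^1_\tau$ is the characteristic function of the integral matrices.

Suppose $\Delta\ne0$. Let $\alpha\ge0$ be least with $\omega=\Delta(\varpi^\alpha,\cdot)\ne0$. By \eqref{eq:sym} and the minimality of $\alpha$, $\omega$ is supported on $\val\det a\ge\alpha$. By \eqref{eq:FPhi}, $\omega$ belongs to a Kloosterman pair with $\hw$ supported on $\val\det c\ge-\alpha$, because $d$ is integral on the support of $\sF\Phi^1$. Let $\mu$ be given by Lemma~\ref{lem:unc}. On $\{\val a=\mu\}$, equation \eqref{eq:sym} becomes $\psi(-1/a_n)=1$. Since $\varpi^{-\mu_n}\cO^\times$ generates the group $\varpi^{-\mu_n}\cO$, we get $\mu_n\le0$. But $\mu$ is nondecreasing with sum $\alpha\ge0$, so $\mu=0$ and $\alpha=0$.

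Thus $\omega(1)\ne0$. On the other hand, $u^*u$ is integral only for integral $u\in N_n(E)$, so $\omega(1)=1-1=0$. This is a contradiction.
\end{proof}

\subsection{Spherical functions}

Let $\mu=(\mu_1\ge\dots\ge\mu_n\ge0)$. On the unitary side let $1_\mu$ be the $K$-invariant function supported on the orbit of $(L_0,\varpi^\mu)$, with value $1$ at $y=y_0$. These functions form a basis of $\cS(X)^K$: Hermitian lattices are diagonalizable since $E/F$ is unramified, units of $F$ are norms, and $K$-invariance forces $A$ to be integral. On the orthogonal side we identify spherical functions having the same Whittaker function. We let $1_\mu$ be the spherical Whittaker function supported on the double coset of $\bm(\varpi^{-\mu})$, with value $1$ there. Write $\mu'\preceq\mu$ if $\mu'_1+\dots+\mu'_i\le\mu_1+\dots+\mu_i$ for all $i$.

\begin{lemma}\label{lem:tri}
On both sides $O(1_\mu,c)=0$ unless $\val c\preceq\mu$, and $O(1_\mu,\varpi^\mu)=1$. In particular, a spherical function is determined by its regular orbital integrals.
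\end{lemma}

\begin{proof}
Let $u$, in the maximal unipotent subgroup of $G$ or $G'$, contribute to the integral. Let $R_i$ be the exterior product of its first $i$ rows. We claim that
\[
\|(c_1\cdots c_i)^{-1}R_i\|\le q^{\mu_1+\dots+\mu_i}\qquad(1\le i\le n).
\]
On the orthogonal side this is the Iwasawa decomposition of $\bm(c)^{-1}u$. On the unitary side, let $M$ consist of the first $n$ rows of $u$. The matrix $M^*c^{-1}M$ depends only on the point of $X$, so its nonzero elementary divisors are the $\varpi^{-\mu_i}$. The coordinates of $(c_1\cdots c_i)^{-1}R_i$ are among its $i\times i$ minors, and the claim follows.

The leading coordinate of $R_i$ is $1$, which gives the first assertion. If $c=\varpi^\mu$, all the $R_i$ are integral, so $u$ is integral and the integral is $1$.
\end{proof}

By the Casselman--Shalika formula \cite{CS}, the map $h'\mapsto\rho(h')\phi'^\circ$ identifies $\Hk'$ with the spherical functions on the orthogonal side. We make this identification. Then $1_{(j,0,\dots,0)}$ is $q^{j(n-1/2)}$ times the character of the $j$-th symmetric power of the standard representation of $\mathrm{Sp}_{2n}(\mathbb C)$.

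For a spherical $f\in\cS(\tX)$ invariant under $\nu\mapsto\cO^\times\nu$, put
\[
Z(f)=\sum_kq^{-k(n-1/2)}\,f|_{d=\varpi^k}\,Y^k,\qquad(\sY f)(L,\nu,A;y)=q^{n-1/2}f(L,\varpi^{-1}\nu,A;y).
\]
Then $Z(f)$ is a Laurent series and $Z(\sY f)=YZ(f)$. Since $(\tau\nu)^\sigma=\tau^{-1}\nu^\sigma$ and $d_{\tau\nu}w=|\tau|^{-n}d_\nu w$, we have
\begin{equation}\label{eq:UY}
\sU\sY=q^{-1}\sY^{-1}\sU .
\end{equation}

On the orthogonal side, for diagonal $A$ the integral of $\mathbf 1_{\Mat_n(\cO)}(Av^{-t})\theta(v)$ over the auxiliary group is $1$ if $\val A=(j,0,\dots,0)$ with $j\ge0$, and is $0$ otherwise. By Lemma~\ref{lem:tri}, therefore,
\begin{equation}\label{eq:L}
Z(f'^\circ)=Z(\sF\Phi'^1)=\frac1{P(Y)},\qquad P(Y)=\prod_{i=1}^n(1-z_iY)(1-z_i^{-1}Y)\in\Hk'[Y].
\end{equation}

\begin{proposition}\label{prop:iota}
Matching defines a linear bijection $\iota:\cS(X)^K\to\Hk'$ with $\iota(\phi^\circ)=1$. There is a homomorphism $\beta:\Hk\to\Hk'$ with $\iota(\rho(h)\phi)=\beta(h)\iota(\phi)$.
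\end{proposition}

\begin{proof}
Define operators $T_k$ on $\cS(X)^K$ and elements $t_k\in\Hk'$ by
\[
Z\bigl(\sU(\phi\otimes\mathbf 1_{\cO^\times})\bigr)=\sum_k(T_k\phi)Y^k,\qquad\frac{P(q^{-1}Y^{-1})}{P(Y)}=\sum_kt_kY^k .
\]
The $T_k$ commute with $\Hk$. The second series equals $(qY)^{-2n}P(qY)/P(Y)$, and
\[
\log\frac{P(qY)}{P(Y)}=\sum_{k\ge1}\frac{1-q^k}{k}\sum_i(z_i^k+z_i^{-k})\,Y^k .
\]
Hence the $t_k$ generate $\Hk'$.

Suppose that $\phi$ matches $h'$. By \eqref{eq:L}, $\phi\otimes\mathbf 1_{\cO^\times}$ matches $f'=\rho(h')P(\sY)f'^\circ$. By \eqref{eq:UY}, $\sU f'=\rho(h')P(q^{-1}\sY^{-1})f'^\circ$. Theorem~\ref{thm:compat} now shows that $T_k\phi$ matches $t_kh'$. Starting from Theorem~\ref{thm:unit}, we find that every element of $\Hk'$ is matched by an element of $\cS(X)^K$.

Let $\phi_\mu$ match the orthogonal function $1_\mu$. If $\mu'$ is maximal among the indices in the expansion of $\phi_\mu$, then $O(\phi_\mu,\varpi^{\mu'})\ne0$ by Lemma~\ref{lem:tri}, so $\mu'\preceq\mu$. Hence $\phi_\mu$ is $\pm1_\mu$ plus lower terms, and the $\phi_\mu$ form a basis. This gives $\iota$. Finally, $\iota\rho(h)\iota^{-1}$ commutes with all the $t_k$. It is therefore multiplication by an element $\beta(h)$ of $\Hk'$, and $\beta$ is a homomorphism.
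\end{proof}

\subsection{Proof of Theorem A}

It remains to show that $\beta=b$. Define $P_G(Y)\in\Hk[Y]$ to be $\prod_{i=1}^{2n}(1-x_iY)$ if $E$ is split, and $\prod_{i=1}^n(1-x_iY^2)(1-x_i^{-1}Y^2)$ otherwise.

\begin{lemma}
The function $P_G(\sY)f^\circ$ vanishes wherever $A$ is degenerate.
\end{lemma}

\begin{proof}
It suffices to treat the points $\xi g$, where $g\in G$, $\xi=(L_0,\nu,A;y_0)$, and $e_1$ lies in the radical of $A$. Let $R=MU$ be the parabolic subgroup stabilizing $Ee_1$. The group $U$ fixes $(L_0,\nu,A)$, and it moves $y_0$ only in the first row and column. So $g\mapsto f^\circ(\xi g)$ is a function on $U\backslash G/K$.

Put $s=(\varpi,1)$ and $e=1$ if $E$ is split, and $s=\varpi$ and $e=2$ otherwise. The element $t=\bm(\diag(s,1,\dots,1))$ is central in $M$, and $\delta_R(t)=q^{e(2n-1)}$. It multiplies $\nu$ by $\varpi^e$ and fixes the rest of $\xi$. Hence
\begin{equation}\label{eq:left}
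(\sY^ef^\circ)(\xi g)=\delta_R(t)^{1/2}f^\circ(\xi t^{-1}g).
\end{equation}
Restriction to $M$, multiplied by $\delta_R^{-1/2}$, identifies functions on $U\backslash G/K$ with functions on $M/(M\cap K)$. There $\Hk$ acts through its Satake embedding in the spherical Hecke algebra of $M$, and the operator on the right of \eqref{eq:left} is the element $x_1^{-1}$ of that algebra. Since $1-x_1Y^e$ divides $P_G(Y)$, the lemma follows.
\end{proof}

The support of $P_G(\sY)f^\circ$ is thus a compact subset of $\{d\ne0\}$, so the power series $P_G(Y)Z(f^\circ)$ is a polynomial. Apply $\iota$. By Theorem~\ref{thm:unit} and \eqref{eq:L}, $P(Y)$ divides $\beta(P_G)(Y)$. If $E$ is split, comparing degrees and constant terms gives $\beta(P_G)=P$. If $E$ is a field, $\beta(P_G)$ is even and of degree at most $4n$, and it has the $4n$ distinct roots $\pm z_i^{\pm1}$. So it equals $P(Y)P(-Y)$.

In both cases $\beta(P_G)=b(P_G)$. The coefficients of $P_G$ and the inverse of the leading coefficient generate $\Hk$. Hence $\beta=b$. \qed

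\section{Singular orbits and smooth transfer}\label{sec:tr}

Now $F$ and $E$ are arbitrary.

\subsection{The deepest orbit}

\begin{lemma}\label{lem:deep}
On each side, with a sign depending only on $n$ and the side,
\[
O\bigl(f|_{d=\pm1},\fo_n\bigr)=\int_FO\bigl((\sU f)^{n-1}(c,\cdot,1),\fo_{n-1}\bigr)\,dc\qquad(f=\sF\Phi,\ \Phi\in\cS(\tY^\flat)).
\]
\end{lemma}

\begin{proof}
Let $L_{**}$ be the analogue of $L_*$ for $X_{n-1}$, and let $L_\dagger$ be the span of $e_1$ and $L_{**}$. Give $L_\dagger$ the scale for which $D_{n-1}=1$ over $\fo_{n-1}$, and give $L_*$ the scale corresponding to it under $\sigma$. Up to sign, both are the scales of the standard bases.

\emph{The unitary side.} Here $L_\dagger=y_{L_*}$ and $L_*=y_{L_\dagger}$. Both Lagrangians have the same group $N^0=N^0_L$, on which $\vartheta$ vanishes. For either of them, Fourier inversion between $N^+_L$ and $\fa_L$ gives
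\[
\int_{N_L^-}\int_{\fa_L}\sF\Phi\bigl((L,\nu,A;y_L)u\bigr)\theta(u)\,dA\,du=\int_{N^0\backslash N}\Phi\bigl((L,\nu,y_L)u\bigr)\theta(u)\,du .
\]
The right side for $(L_*,\Phi)$ equals the right side for $(L_\dagger,\Phi\circ\sigma)$. For $L_*$, the left side is the integral over $\fo_n$.

For $L_\dagger$, the set $\fa_{L_\dagger}$ consists of all forms whose restriction $A_1$ to $L_{**}$ lies in $\fa_{L_{**}}$. Each such form arises uniquely from some $\diag(c,A_1)$ by an element $e_1\mapsto e_1+w$, $w\in L_{**}$, of $U_{n-1}\cap N^0$. The Jacobian is $|\det A_1|^2=1$. The group $N^-_{L_\dagger}$ is the product of $N^-_{L_{**}}$ and the remaining root groups of $U_{n-1}$. So the left side for $(L_\dagger,\Phi\circ\sigma)$ is the right side of the lemma.

\emph{The orthogonal side.} Write $b_i=\sum_jW_{ij}e_{-j}+\delta_{in}e_\pm$ on $\cY(L_*)$. The integral over $\fo_n$ runs over the lower triangular $A$ with diagonal $A_*$, with weight $\psi(\sum(-1)^iA_{i+1,i})$. By Fourier inversion it is the integral of $\Phi$, with weight $\psi(\sum(-1)^iW_{ii})$, over
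\[
\mathfrak B=\{W:\ W_{i,i+1}=(-1)^{i+1},\ \ W_{ij}=0\text{ for }j>i+1\}.
\]
Let $\mathfrak B_0\subset\mathfrak B$ be the subset where the first column vanishes. Let $N^1\subset U_{n-1}$ be the product of the $n$ root groups which add multiples of $e_{-1}$ to $e_{-2},\dots,e_{-n},e_\pm$. Then $\mathfrak B=\mathfrak B_0N^1$, with Jacobian $1$, and the weight transforms by $\theta$ under $N^1$.

The involution maps $\mathfrak B_0$ into $\cY(L_\dagger)$. In the basis $e_1,e_{-2},\dots,e_{-n}$ it is $W\mapsto-W$. A second Fourier inversion turns the integral over $\mathfrak B_0$ into an integral of $\sU f$, with weight $\psi(\sum(-1)^{i-1}A_{i+1,i})$. Its domain consists of all $A\in\cA(L_\dagger)$ whose lower right block $A_1$, of size $n-1$, lies in $\fo_{n-1}$. Each such $A$ arises uniquely from some $\diag(c,A_1)$ under the remaining root groups of $U_{n-1}$, namely $e_1\mapsto e_1+w$ with $w\in L_{**}$, and the auxiliary ones. The Jacobian is $1$, and the weight becomes $\theta$ times the weight of $\fo_{n-1}$. This proves the lemma.
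\end{proof}

\begin{proof}[Proof of Theorem B(2)]
We use induction on $n$, the case $n=0$ being trivial. Let $\phi$ match $\phi'$, and let $g\in C_c^\infty(F^\times)$. Then $f=\phi\otimes g$ matches $f'=\phi'\otimes g$.

Let $m<n$. Fix a level of $D_m$, and take a regular orbital integral of $f^m$ and of $f'^m$ in the variable in $H_{n-m}$. By \eqref{eq:descent} we obtain, after inserting the transfer factors, matching Schwartz functions on $X_m$ and $X'_m$. By induction their integrals over $\fo_m$ agree up to a power of $\lambda$. Also $\eta_m$ is a power of $\eta(-1)=\lambda^2$ on $\fo_m$. So the integrals of $f^m$ and $f'^m$ over $\fo_m$ match as functions on $H_{n-m}$, up to a power of $\lambda$. Since $g$ is arbitrary, Proposition~\ref{prop:JY}(3) gives the assertion for all orbits with this $m$.

For $m=n$, choose $g$ with $g(1)=g(-1)=1$, and replace $f'$ by an equivalent element of $\sF\cS(\tY'^\flat)$. By Theorem~\ref{thm:compat}, $\epsilon\,\sU f$ matches $\sU f'$. By \eqref{eq:descent} and induction, the two integrands in Lemma~\ref{lem:deep} agree for all $c\ne0$, up to a fixed power of $\lambda$. The lemma gives the assertion for $\fo_n$.
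\end{proof}

\subsection{Proof of Theorem B(1)}

Call a function on either side \emph{transferable} if it matches a function on the other side. We prove by induction on $n$ that all of $\cS(\tX)$ and $\cS(\tX')$ is transferable. Applying this to $\phi\otimes g$ and restricting to $d=1$ gives the statement for $X$ and $X'$.

\smallskip\noindent\emph{Step 1: $\cS(\tX^j)$ is transferable for $j<n$.} By \eqref{eq:descent} we must transfer Schwartz functions on $H_{n-j}\times X_j\times F^\times$. Proposition~\ref{prop:JY}(1) and the induction hypothesis handle pure tensors, and this suffices for nonarchimedean $F$. For archimedean $F$, the matching pairs for each factor form a closed subspace of a product of two nuclear Fr\'echet spaces, and this subspace projects onto both. Completed tensor products preserve such surjections \cite[\S2.3]{AG2}, and orbital integrals are continuous. The claim follows.

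\smallskip\noindent\emph{Step 2.} Let $\Sigma$ be the closed $N$-stable set of Lagrangians $\{L:e_{-1}\in L\}$ on the unitary side, and $\{L_*\}$ on the orthogonal side. The orbit $\fo_n$ lies over $\Sigma$. By Proposition~\ref{prop:orbits}, every point of the open set $\{L\notin\Sigma\}$ outside $\bigcup_j\tX^j$ is irrelevant. By Lemma~\ref{lem:remove} and Step~1, every Schwartz function on this open set is transferable.

\smallskip\noindent\emph{Step 3.} Up to equivalence, any test function is $\sF\Phi$ with $\Phi\in\cS(\tY^\flat)$. The Lagrangians $L$ and $L^\sigma$ are complementary on the unitary side and distinct on the orthogonal side, so they never both lie in $\Sigma$. Hence $\Phi=\Phi_1+\Phi_2\circ\sigma$, with $\Phi_1,\Phi_2$ Schwartz functions on $\tY^\flat\cap\{L\notin\Sigma\}$. Then
\[
\sF\Phi=\sF\Phi_1+\sU\sF\Phi_2 .
\]
By Step~2, $\sF\Phi_1$ and $\sF\Phi_2$ are transferable, and a transfer to the orthogonal side may be taken in $\sF\cS(\tY'^\flat)$. By Theorem~\ref{thm:compat}, $\sU\sF\Phi_2$ is transferable as well. \qed

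\section{The global identity}\label{sec:gl}

\subsection{Proof of Theorem C}

Let $\psi$ be a nontrivial character of $\mathbb A/k$. The constructions of Section~\ref{sec:not} make sense over $k$. On either side put
\begin{equation}\label{eq:global}
I(\phi)=\int_{N(k)\backslash N(\mathbb A)}\sum_{\xi\in X(k)}\phi(\xi u)\,\theta(u)\,du ,
\end{equation}
where $\phi(\xi u)$ is evaluated using any rational $y$. On the orthogonal side this is the Kuznetsov distribution. On the unitary side it is the sum, over Hermitian forms $A$, of the integrals of the automorphic kernels against the Shalika period of $S_A$ and the Whittaker period. It converges absolutely, since $X$ is quasi-affine and $N(k)\backslash N(\mathbb A)$ is compact.

Unfold the sum into $N(k)$-orbits. The arguments of the appendices are linear algebra over $k$, and they show that an irrelevant point remains irrelevant over every completion. So irrelevant orbits contribute $0$. A relevant orbit is an affine space, and its stabilizer is a split unipotent group, of Tamagawa volume $1$. Our self-dual measures multiply to Tamagawa measures. Hence
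\[
I(\phi)=\sum_o\prod_vO(\phi_v,o),
\]
where $o$ runs over the data with $c_i\in k^\times$. We have $\prod_v\lambda_v=1$ by \cite{Wei}, and $\prod_v\eta_v=1$ on $k^\times$. So $\prod_v\gamma_v(o)=1$, and Theorem~B(2) gives $I(\phi)=I(\phi')$. Matching pairs exist by Theorems~A and~B(1). \qed

\subsection{Shalika characters}\label{ss:twist}

The line bundle of scales is the square of a line bundle $\mathcal L$, equivariant under the simply connected group and hence under $N$. On the unitary side this holds because the stabilizer of $L_0$ in $\mathrm{SU}(V)$ acts on $\wedge^nL_0$ through $F^\times$. On the orthogonal side $\mathcal L$ is the bundle of pure spinors. Fix $t_0\in\mathcal L(L_0)$ with $t_0^2=\nu_0$.

Let $\chi$ be a unitary character of $F^\times$, or of $\mathbb A^\times/k^\times$. A \emph{$\chi$-test function} depends also on a nonzero $t\in\mathcal L(L)$ and is multiplied by $\chi(s)$ under $t\mapsto st$. Regular orbital integrals are taken at $t_0$. For split $E$, this multiplies the Shalika character by $\chi\circ\det$. On the orthogonal side it gives the Kuznetsov formula of $\mathrm{GSpin}_{2n+1}$ with central character $\chi$.

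\begin{proposition}
Theorems B and C hold for $\chi$-test functions. If the data and $\chi$ are unramified, the basic functions match. If moreover $E$ is split, their Hecke translates match under the homomorphism dual to $\mathrm{GSp}_{2n}(\mathbb C)\subset\GL_{2n}(\mathbb C)$.
\end{proposition}

\begin{proof}
We must lift $\sigma$ to the variable $t$. The variety $\tY^\flat/\mathbb G_m$ is an affine bundle over a flag variety, minus a subset of codimension at least two. So its Picard group is torsion-free and its units are constant. The square of $\mathcal L\otimes\sigma^*\mathcal L$ is trivialized by the pairing of scales. Hence this bundle has a trivialization, which is unique up to a constant and therefore $N$-invariant. This defines $t\mapsto t^\sigma$. By Lemma~\ref{lem:swap}, we may normalize it so that $t_0^\sigma=(\det a)\,t_0u_a$ at $(L_0,y_a)$.

Now $\sigma$ exchanges $\chi$ and $\chi^{-1}$, $\sigma^2$ multiplies $t$ by $(-1)^n$, and \eqref{eq:swap} acquires the factor $\chi(\det a)$ on both sides. So Theorem~\ref{thm:compat} still holds. In \S\ref{ss:descent}, identify $\mathcal L(L)$ equivariantly with $\mathcal L(L_1)$, matching the vectors $t_0$. Choose the base vector $t$ over $L_*$ inductively, to correspond under $\sigma$ to the one over $L_\dagger$. Then \eqref{eq:descent} and Lemma~\ref{lem:deep} are unchanged, and so are the proofs of Theorems~B and~C.

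If $\chi$ is unramified, write $\chi=\chi_1^2$ with $\chi_1$ unramified. Multiplication by $\chi_1(\det_{t^2}A)$ carries ordinary test functions to $\chi$-test functions. It multiplies $O(\cdot,c)$ by $\chi_1(\det c)$ on both sides. It twists the actions of $\GL_{2n}$ and $\mathrm{GSpin}_{2n+1}$ by $\chi_1$ of the determinant and of the spinor norm. The last two assertions therefore follow from Theorem~A.
\end{proof}

\appendix

\section{Hermitian matrices}\label{app:H}

The arguments follow the method of \cite{J1,J2}.

\begin{proof}[Proof of Proposition~\ref{prop:inv}]
It suffices to treat one $\varphi$. For $a\in F^\times$ and invertible $C\in H_{n-1}$ put
\begin{align*}
\varphi^a(B)&=\int_{E^{n-1}}\varphi\begin{pmatrix}a&av\\av^*&B+av^*v\end{pmatrix}\psi(\Tr v_1)\,dv,\\
g(c,C)&=\int_{E^{n-1}}\widehat\varphi\begin{pmatrix}c+vCv^*&-vC\\-Cv^*&C\end{pmatrix}\psi(\Tr v_1)\,dv,
\end{align*}
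and $\varphi_C(a,x)=\int\varphi\left(\begin{smallmatrix}a&x\\x^*&B\end{smallmatrix}\right)\psi(\tr BC)\,dB$. A change of variables gives
\[
\widehat{\varphi^a}(C)=|a|^{2-2n}\int\varphi_C(a,x)\,\psi\bigl(a^{-1}(\Tr x_1-xCx^*)\bigr)\,dx .
\]
Fourier inversion in $c$ gives
\[
\int g(c,C)\psi(-ac)\,dc=\int\psi(a\,vCv^*+\Tr v_1)\Bigl(\int\varphi_C(a,x)\psi(-\Tr vCx^*)\,dx\Bigr)dv .
\]
By Weil's formula \cite{Wei}, which holds in every characteristic, the Fourier transform of the distribution $\psi(vSv^*)$ on $E^{n-1}$ is $\lambda^{n-1}\eta(\det S)|\det S|^{-1}\psi(-xS^{-1}x^*)$. Taking $S=aC$, we obtain
\[
(\eta|\cdot|)(\det C)\int g(c,C)\psi(-ac)\,dc=\lambda^{n-1}(\eta|\cdot|)(a)^{n-1}\,\psi\bigl(-(C^{-1})_{11}/a\bigr)\,\widehat{\varphi^a}(C).
\]
On the $N_{n-1}(E)$-orbit of $c'$ we have $(C^{-1})_{11}=1/c_2$. Integrate over this orbit. All the integrands are Schwartz functions of $c$ and the unipotent variables, since these variables parametrize a closed subvariety. We get \eqref{eq:inv} for the pair attached to $(\eta|\cdot|)(a)^{n-1}\varphi^a$.
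\end{proof}

To prove that a point is irrelevant we use a Cayley transform. Choose $\zeta\in E$ with $\zeta+\bar\zeta=1$. If a strictly triangular operator $u$ is skew for a possibly degenerate Hermitian or skew-Hermitian form, then
\begin{equation}\label{eq:cayley}
(1+\bar\zeta u)(1-\zeta u)^{-1}
\end{equation}
preserves that form, and it has the same simple root coordinates as $u$. So it suffices to show that $\vartheta$ is nonzero on the linearized stabilizer. This linear condition can be checked after an extension of scalars which splits $E$.

\begin{proof}[Proof of Proposition~\ref{prop:JY}]
We use the first action and induction on $n$; the case $n=1$ is trivial. Where the $i$-th leading minor $\Delta_i$ is nonzero, with $0<i<n$, block elimination reduces all three assertions to ranks $i$ and $n-i$, as in \S\ref{ss:descent}. The extra transfer factor is $\eta(\Delta_i)^{n-i}$. It remains to study $Z=\{\Delta_1=\dots=\Delta_{n-1}=0\}$. Let $J_e$ be the matrix with ones in the positions $i+j=e$ and zeros elsewhere. Let $H^{>e}$ and $H^{\le e}$ be the subspaces supported on $i+j>e$ and on $i+j\le e$.

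(2) The point $0$ is irrelevant. Let $W\in Z$ be nonzero and not irrelevant, and let $e$ be the least $i+j$ with $W_{ij}\ne0$. Split $E$. For $i+j=e-1$ let $R$ be the matrix unit in position $(j,i)$. Then $u=RW$ and $v^t=-WR$ are strictly upper and lower triangular, and $v^tW+Wu=0$. The value of $\vartheta$ on $(u,v)$ is $W_{i,j+1}-W_{i+1,j}$, where entries out of range are $0$. So the entries with $i+j=e$ are all equal, and they would vanish if $e>n+1$. Hence $\Delta_{e-1}\ne0$, and $e=n+1$. Thus $W\in aw_n+H^{>n+1}$ with $a\in F^\times$. By Gaussian elimination this set is one orbit. It is relevant, because $\vartheta(u)=a^{-1}\tr(J_{n+2}\,u^*aw_nu)$.

(3) The integral over this orbit is
\begin{align*}
I(\varphi,a)&=\int_{H^{>n+1}}\varphi(aw_n+x)\,\psi(a^{-1}\tr J_{n+2}x)\,dx\\
&=\int_{H^{\le n+1}}\widehat\varphi(a^{-1}J_{n+2}+x)\,\psi(-a\tr w_nx)\,dx,
\end{align*}
by Fourier inversion. Write the off-diagonal block in the last integral as $-vC$, where $C$ is the lower right block. This shows that it is $|a|^{2-2n}$ times the integral over $c\in F$ of the orbital integral of $\widehat\varphi$ at $\diag(c,a^{-1}w_{n-1})$, for the second action. By Proposition~\ref{prop:inv}, the Fourier transform preserves matching up to a power of $\lambda$. So (3) follows by induction.

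(1) For split $E$ there is nothing to prove, and for $\mathbb C/\mathbb R$ this is the main theorem of \cite[\S3.1]{AG2}. Let $F$ be nonarchimedean, and let $\varphi$ be a function on either space. The two expressions above show that $I(\varphi,\cdot)\in C_c^\infty(F^\times)$. The second also shows that every element of $C_c^\infty(F^\times)$ is $I(\varphi_1,\cdot)$ for some $\varphi_1$ with $\widehat\varphi_1$ supported where $\det C\neq0$. Such a $\varphi_1$ has a transfer, by induction and Proposition~\ref{prop:inv}. So we may assume that $I(\varphi,\cdot)=0$. Apply the localization principle \cite[\S1.4]{Ber} to the invariant function $a$ on $Fw_n+H^{>n+1}$, and Lemma~\ref{lem:remove} to the rest of $Z$. We find that $\varphi$ is equivalent to a function supported off $Z$, which has a transfer by induction.
\end{proof}

\section{Geometric computations}\label{app:geom}

We prove Proposition~\ref{prop:orbits}. Let $(L,\nu,A)$ be a point which is not irrelevant. By the Bruhat decomposition we may assume that $L$ is spanned by basis vectors. For split $E$ on the unitary side, this refers to the first component of $L$, in $F^{2n}$.

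\smallskip\noindent\emph{The unitary side.} The vector group $N^+_L$ fixes the point, so $A\in\fa_L$. Extend scalars to split $E$, and write $L=\langle\bv_i:i\in I\rangle\subset F^{2n}$. Then $\vartheta$ is a signed sum of the simple root coordinates of $\GL_{2n}$. By the trace pairing, $A$ is a map $L\to y_L$. Extend it by zero on $y_L$ to an operator of square zero. The condition $A\in\fa_L$ says that, for $i\in I$, the image of $\bv_i$ is a combination of earlier basis vectors, plus $\pm\bv_{i+1}$ if $i+1\notin I$.

Suppose that $i\in I$ and $i+2\notin I$, with $i+2\le2n$. Let $R$ send $\bv_{i+2}$ to $\bv_i$ and the other basis vectors to $0$. The operator $u=AR+RA$ is strictly triangular, preserves $L$ and $y_L$, and commutes with $A$. Exactly one of its simple root coordinates is nonzero. It comes from $\bv_{i+1}\mapsto\pm\bv_{i+2}\mapsto\pm\bv_i$ if $i+1\in I$, and from $\bv_{i+2}\mapsto\bv_i\mapsto\pm\bv_{i+1}$ otherwise. By \eqref{eq:cayley} the point would be irrelevant.

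So $i\in I$ implies $i+2\in I$ whenever $i+2\le 2n$. Since $|I|=n$, there is $0\le\ell\le n$ with
\[
I=\{\ell+1,\ell+3,\dots,2n-\ell-1\}\cup\{2n-\ell+1,\dots,2n\}.
\]
Thus $L$ is the sum of $\langle e_1,\dots,e_\ell\rangle$ and the Lagrangian $L_*$ of rank $m=n-\ell$. The restriction of $A$ to the latter lies in $\fa_{L_*}$. This is the assertion.

\smallskip\noindent\emph{The orthogonal side.} If $e_{-i}$ and $e_{i+1}$ lie in $L$, then the $i$-th simple root group fixes $L^+$ pointwise, and the point is irrelevant. Hence $L=\langle e_1,\dots,e_\ell,e_{-\ell-1},\dots,e_{-n}\rangle$ for some $\ell$. Put $m=n-\ell$, let $A_i$ be the $i$-th component of $A$, and write $A_{ji}=A_i(e_{-j})$ for $j>\ell$. We must show that
\begin{equation}\label{eq:tri}
A_{ji}=(-1)^{i-\ell}\delta_{ij}\qquad(\ell<j\le i\le n).
\end{equation}

Let $x$ be $s$ times the $j$-th unit column, with $j>\ell$. Then $\bn(x,xx^t)$ fixes $L$ pointwise, and it moves the last vector of $y_L$ by $(-1)^mse_{-j}$. So $\vartheta_\xi=s(\delta_{jn}-(-1)^mA_{jn})$ on it, which proves \eqref{eq:tri} for $i=n$.

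Suppose that \eqref{eq:tri} holds for the components after the $i$-th, and let $\ell<j\le i$. Since $A_{i+1}$ vanishes on $e_{-\ell-1},\dots,e_{-i}$, the transvection $l\mapsto l+sA_{i+1}(l)e_{-j}$ of $L$ extends to an element of $N$ fixing $e_\pm$. On this element $\vartheta=-s\delta_{ij}A_{i+1,i+1}$. It replaces $A_k$ by $A_k-sA_{jk}A_{i+1}$, and so it changes only the components with $k\le i$. The auxiliary element with $v_{k,i+1}=-sA_{jk}$ for $k\le i$ restores $A$ and fixes $y_L$. On the product of the two elements,
\[
\vartheta_\xi=-s(\delta_{ij}A_{i+1,i+1}+A_{ji}).
\]
This must vanish for all $s$, and \eqref{eq:tri} follows by descending induction on $i$. \qed

\end{document}
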